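\documentclass{article}
\usepackage{a4,amsmath,amssymb,amsthm,amscd}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\aCH}{\widehat{\mathrm{CH}}}
\newcommand{\ach}{\widehat{\mathrm{ch}}}
\newcommand{\aTd}{\widehat{\mathrm{Td}}{}^{R}}
\newcommand{\aG}{\widehat G_0}
\newcommand{\atau}{\widehat\tau}
\newcommand{\tD}{\widetilde D}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theor}{Theorem}[section]
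\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}

\title{An arithmetic Riemann-Roch theorem for singular schemes and proper morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the arithmetic Riemann-Roch theorem, in all degrees, to every proper morphism of separated schemes of finite type over $\Z$, with arbitrary singularities at the finite and at the infinite places.
\end{abstract}

\noindent{\bf Mathematics Subject Classification}: 14G40, 14C40, 58J52

\section{Introduction}

The Riemann-Roch theorem of Baum, Fulton and MacPherson \cite{BFM}, as extended by Fulton and Gillet \cite{FG} (see \cite[18.3, 20.1]{Fulton}), provides for each separated scheme of finite type over $\Z$ a map $\tau$ from the Grothendieck group of coherent sheaves to the rational Chow group, such that
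$$
\begin{CD}
G_0(Y) @>{\tau}>> \CH_\cdot(Y)_\Q\\
@V{g_*}VV @VV{g_*}V\\
G_0(B) @>{\tau}>> \CH_\cdot(B)_\Q
\end{CD}
\qquad\qquad{\rm (RR)}
$$
commutes for every proper morphism $g:Y\to B$. On a regular scheme, $\tau$ is the Chern character multiplied by the Todd class.

Gillet, R\"ossler and Soul\'e \cite{GRS} lifted the regular case to Arakelov theory. They assume that $Y$ and $B$ are regular, flat and quasi-projective over $\Z$, and that $g$ is flat, projective and smooth over $\Q$, and they prove that
\begin{equation}\label{grs}
\ach(g_*y)=g_*\big(\widehat{\Td}(g)\cdot(1-a(R(Tg_\CC)))\cdot\ach(y)\big).
\end{equation}
The direct image on the left is defined by the analytic torsion form of Bismut and K\"ohler. They leave open the problem of admitting singularities at finite places and more general morphisms.

We shall remove all of these assumptions. For every separated scheme of finite type over $\Z$ we define a Grothendieck group $\aG$ of metrized coherent sheaves and a map $\atau$, and we prove that
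$$
\begin{CD}
\aG(Y) @>{\atau}>> \aCH_\cdot(Y)_\Q\\
@V{g_*}VV @VV{g_*}V\\
\aG(B) @>{\atau}>> \aCH_\cdot(B)_\Q
\end{CD}
\qquad\qquad{\rm (ARR)}
$$
commutes for every proper $g$. The schemes may be singular or non-reduced, even over $\Q$, and they need not be flat or quasi-projective. The diagram (ARR) maps onto (RR), and it gives back (\ref{grs}) in the situation of \cite{GRS}. The map $\atau$ is unique, and it is an isomorphism modulo torsion. On a closed subscheme of a regular scheme flat over $\Z$, it is given by an explicit localized Chern character. All this is stated in Theorem \ref{main}.

To formulate the result one has to say what a metric on a coherent sheaf over a singular variety is, and what its direct image is. We show that there is exactly one way to extend these notions from the smooth case (Theorem \ref{metrics}). The central step of the proof is to identify these metrics with hermitian resolutions on an ambient manifold, corrected by currents on the singular variety itself.

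Here is what was known. Gillet and Soul\'e \cite{GS8} constructed a map of Baum-Fulton-MacPherson type for quasi-projective schemes with smooth generic fibre. They proved the Riemann-Roch formula in degree one for projective morphisms which are smooth over $\Q$. Faltings \cite{Faltings} proposed an approach to higher degrees, and the proof of (\ref{grs}) in \cite{GRS} rests on Bismut's immersion theorem \cite{Bismut}. Zha's unpublished thesis \cite{Zha}, which we know only from the accounts in \cite{GRS} and \cite{BFL2}, treats projective morphisms of arithmetic varieties with a direct image that does not use analytic torsion. Tang \cite{Tang} proved a fixed point formula for singular schemes with smooth generic fibre. The closest result is that of Burgos Gil, Freixas i Montplet and Li\c tcanu \cite{BFL1,BFL2,BFL3}, who extended analytic torsion and (\ref{grs}) to all projective morphisms of \emph{regular} arithmetic varieties. It is the analytic input of this article (Theorem \ref{bfl}). As far as we know, no earlier version of (\ref{grs}) allows a singular generic fibre.

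Our tools have the following origins. The graph construction is MacPherson's, and was brought into Arakelov theory in \cite{GS8}. Descent along envelopes is due to Fulton and Gillet \cite{FG,Gillet}. The use of determinant functors in this subject goes back to Deligne \cite{Deligne}, and that of rational equivalences as isomorphisms to Franke \cite{Franke}. Deformation to the normal cone is applied to Bott-Chern currents in \cite{BGS3} and \cite{BL}. We stress that our torsion currents on singular complex varieties are obtained from those of manifolds; we claim no spectral interpretation for them.

Section 2 introduces the groups and their direct images, Section 3 states the theorem, and Section 4 proves it.

\section{Arithmetic Grothendieck and Chow groups}

A \emph{scheme} will be separated and of finite type over $\Z$. A \emph{real variety} is separated and of finite type over $\R$, and a \emph{manifold} is a smooth real variety. A \emph{test scheme} is an integral, regular, quasi-projective scheme; it is either flat over $\Z$ or smooth over a finite field. By de Jong \cite[Th. 4.1, Th. 8.2]{dJ}, every integral scheme has an alteration by a test scheme, and one can arrange that a given proper closed subset pulls back to a union of regular divisors.

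Let $X$ be a scheme or a real variety. We view $X(\CC)$ as a reduced analytic space, with conjugation $F_\infty$. Smooth forms and metrics on it are locally restrictions from an ambient complex manifold, and currents are dual to compactly supported forms \cite{BH}. Metrics are always $F_\infty$-invariant. Let $D_p(X)$ be the space of real currents of bidimension $(p,p)$ on which $F_{\infty*}$ acts by $(-1)^p$. Let $\tD_p(X)$ be its quotient by the currents in $\mathrm{Im}\,\partial+\mathrm{Im}\,\ov\partial$. We drop $p$ to denote the direct sum, and we write $dd^c=\frac{i}{2\pi}\partial\ov\partial$.

An \emph{$n$-chain} is an element of $C_n(X)=\bigoplus_{x\in X}K^M_n(k(x))_\Q$, that is, a combination of pairs $(V,\sigma)$ with $V$ integral and $\sigma$ a Milnor symbol. The residue maps $d$ make $C_\cdot(X)$ a complex, covariant for proper morphisms \cite{Kato,Rost}. We normalize them so that a uniformizer in the first place is deleted without sign. Thus $0$-chains are cycles and $d(V,f)=\dv f$. Put
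$$
\ell(V,f)=\log|f|^2\,\delta_{V(\CC)}\in\tD(X).
$$
The map $\ell$ commutes with direct images, and $\ell\circ d=0$ on $C_2(X)$ (apply \cite[proof of Th. 3.3.5]{GS2} on a resolution of $V$).

\begin{defin}
For a scheme $X$, the group $\aCH_\cdot(X)_\Q$ is the quotient of $C_0(X)\oplus\tD(X)$ by the elements $(d\phi,-\ell(\phi))$, $\phi\in C_1(X)$. Its part of degree $p$ is generated by the cycles of dimension $p$ and by $\tD_p(X)$.
\end{defin}

We write $z$ for $(z,0)$ and $a(\eta)$ for $(0,\eta)$. These groups are covariant for proper morphisms. If $g$ is a flat local complete intersection (l.c.i.) morphism, smooth over $\Q$, then pull-back of cycles and currents defines $g^*$, which commutes with direct images in cartesian squares.

On a flat test scheme $Y$, the group $\aCH_\cdot(Y)_\Q$ contains the ring $\aCH{}^\cdot(Y)_\Q$ of \cite{GS2} and is a module over it (\cite{BKK}, \cite[\S2]{BFL3}). On cycles in closed fibres the action is that of ordinary intersection theory. Over a finite field both groups are the usual Chow group. The projection formula holds for proper morphisms of test schemes.

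\begin{lemma}\label{cap}
Suppose given classes $\gamma_Y\in\aCH{}^\cdot(Y)_\Q$, for all proper $\pi:Y\to X$ with $Y$ a test scheme. Assume that they are compatible with pull-backs and that their curvatures come from one closed form $\omega(\gamma)$ on $X(\CC)$. Then there is a unique endomorphism $\gamma\cap$ of $\aCH_\cdot(X)_\Q$ such that $\gamma\cap a(\eta)=a(\omega(\gamma)\eta)$ and $\gamma\cap\pi_*\beta=\pi_*(\gamma_Y\cdot\beta)$.
\end{lemma}

\begin{proof}
For $V\subset X$ integral, choose an alteration $\pi:Y\to V$ by a test scheme, of degree $e$, and put $\gamma\cap[V]=e^{-1}\pi_*\gamma_Y$. Two choices are dominated by a third, so this is well defined. Suppose that $\pi:Y\to X$ has an image $V$ of smaller dimension. After altering $Y$, the map $\pi$ factors through a test scheme altering $V$, so $\pi_*\gamma_Y=0$ by the projection formula. The second identity follows for all cycles $\beta$. Finally, each relation on $X$ is a rational combination of direct images of relations on test schemes.
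\end{proof}

The lemma applies to the classes $a(\alpha)$ with $\alpha$ a smooth form, and to the characteristic classes \cite{GS3} of a perfect complex which is represented on $X_\R$ by a bounded complex of hermitian bundles. These operators commute with $g^*$. On currents this is clear. On a cycle, an alteration reduces us to a test scheme on which all bundles have full flags. The class is then a polynomial in first Chern classes plus a class $a(\alpha)$, and one uses the formula $\widehat c_1(\ov L)\cap[V]=(\dv s,-\log\|s\|^2\delta_V)$. We put
$$
\aTd(\ov E)=\widehat{\Td}(\ov E)\cdot(1-a(R(E))),
$$
where $R$ is the additive genus of Gillet and Soul\'e, with power series
$$
\sum_{m\ \mathrm{odd}}\Big(2\zeta'(-m)+\zeta(-m)\sum_{j=1}^m\frac1j\Big)\frac{x^m}{m!}.
$$
The class $\aTd$ is multiplicative.

\medskip
We come to metrics. Let $A$ be an abelian group. A \emph{determinant functor} $H$ on $X$ with group $A$ attaches an $A$-torsor $H(F)$ to each complex $F$ with bounded coherent cohomology, functorially for quasi-isomorphisms. It also attaches to each exact sequence $0\to F'\to F\to F''\to0$ a natural sum $H(F')\times H(F'')\to H(F)$. Sums are equivariant in each variable, associative for two-step filtrations, and commutative for direct sums. A \emph{morphism over} a homomorphism $\alpha:A\to A'$ is a natural family of $\alpha$-equivariant maps preserving sums. The \emph{trivial} functor is $F\mapsto A$.

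Let $\Det(X,A)$ be the groupoid of these functors. It is contravariant for proper maps, by $H\mapsto H\circ Rf_*$. The universal determinant functor takes its values in the $1$-type of the $K$-theory spectrum \cite{Deligne,MTW}. Hence $\Det(X,A)$ is the groupoid of maps from the spectrum $G(X)$ to the Eilenberg-Mac\,Lane spectrum with $\pi_1=A$. This has the following consequences.

\begin{description}
\item[(D-1)] The category of complexes may be replaced by that of coherent sheaves. If $X$ is closed in a regular $P$, it may be replaced by that of bounded complexes of vector bundles on $P$ which are exact off $X$.
\item[(D-2)] Each $H$ induces a map $\rho:G_1(X)\to A$. If $A$ is divisible, $H$ is isomorphic to the trivial functor if and only if $\rho=0$.
\item[(D-3)] The functors $F\mapsto\OO(l)\boxtimes F$, $0\le l\le n$, induce an equivalence $\Det(\PP^n_X,A)\simeq\Det(X,A)^{n+1}$.
\end{description}

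An \emph{envelope} is a proper morphism which is surjective on points with values in any field.

\begin{lemma}\label{descent}
Let $\mathcal B$ be a full subcategory of the proper $X$-schemes, such that every proper $X$-scheme has an envelope in $\mathcal B$. Then $\Det(X,A)$ is equivalent to the groupoid of compatible families of objects of the $\Det(Y,A)$, $Y\in\mathcal B$.
\end{lemma}

\begin{proof}
If $Y_\cdot$ is the \v Cech nerve of an envelope of $Y$, then $\mathrm{hocolim}\,G(Y_\cdot)\simeq G(Y)$ (\cite{Gillet}, \cite[\S3]{GS09}). So $\Det(-,A)$ is a stack for envelopes. Choose an envelope $Y_0\to X$ in $\mathcal B$. Given a compatible family of morphisms, the two pull-backs to $Y_0\times_XY_0$ of its member on $Y_0$ agree, because they agree on an envelope in $\mathcal B$. This member therefore descends uniquely to $X$. It induces the given morphism on each $Y\in\mathcal B$, as one sees on an envelope of $Y\times_XY_0$. This proves full faithfulness, over $X$ and likewise over any proper $X$-scheme. A compatible family of objects now gives a descent datum on $Y_0$, hence an object over $X$. Descent along $Y\times_XY_0\to Y$ identifies its pull-backs with the given family.
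\end{proof}

Let $M$ be a manifold. A \emph{hermitian structure} on a complex $F$ is a representation of $F$ by a bounded complex of hermitian bundles, up to the equivalence of \cite{BFL1}. In a distinguished triangle, structures on two terms induce one on the third, by forming a cone with the orthogonal sum metric. In particular, structures on the relative tangent complexes of two composable morphisms induce one for the composite, and this operation is associative \cite[\S5]{BFL1}. Two structures $k,k'$ have a Bott-Chern class, with $dd^c\,\wt\ch(k,k')=\ch(k)-\ch(k')$.

Let $\Met_M(F)$ be the set of symbols $m=k+\eta$, with $\eta\in\tD(M)$, subject to $k=k'+\wt\ch(k,k')$. This is a determinant functor: its axioms are checked on filtered complexes of vector bundles, with termwise orthogonal sum metrics. We put $\ch(m)=\ch(k)+dd^c\eta$ and, over $\Z$, $\ach(F,m)=\ach(F,k)+a(\eta)$. We call $m$ \emph{smooth} if $\eta$ is. An acyclic complex has the \emph{zero metric}, which comes from the zero complex. We quote the following from \cite{BFL2,BFL3}, for the torsion theory which extends that of \cite{BK}, and in the normalizations of \cite{GRS}.

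\begin{theor}[Burgos Gil, Freixas i Montplet, Li\c tcanu]\label{bfl}
Let $f:M\to M'$ be a projective morphism of manifolds, with a hermitian structure $\ov T_f$ on its tangent complex. There is a morphism $f_*:\Met_M\to\Met_{M'}\circ Rf_*$ over $\eta\mapsto f_*(\Td(\ov T_f)\eta)$, with the following properties.
\begin{description}
\item[(T-1)] $\ch(f_*m)=f_*(\Td(\ov T_f)\ch(m))$.
\item[(T-2)] $(f'f)_*=f'_*f_*$, where $f'f$ has the composite structure.
\item[(T-3)] $f_*(f^*k\otimes m)=k\otimes f_*m$ for a hermitian structure $k$ on a complex over $M'$.
\item[(T-4)] If $m$ is smooth, the wave front set of $f_*m$ lies in the set of normal directions of $f$, and $f_*m$ commutes with any base change transverse to $f$.
\item[(T-5)] Suppose that $f$ is smooth, that $\ov T_f$ comes from a K\"ahler metric $h_M$, and that $(U,h^U)$ is an $f$-acyclic hermitian bundle. Then $f_*h^U=h_{L^2}-T(h_M,h^U)$, where $T$ is the torsion form of \cite{BK}.
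\item[(T-6)] If $f$ and $F$ come from a projective morphism of flat test schemes and a complex on its source, then $\ach(Rf_*F,f_*m)=f_*(\aTd(\ov T_f)\,\ach(F,m))$.
\end{description}
\end{theor}

Choose a hermitian structure $\ov T_M$ on the tangent bundle of $M$. Let $H_M$ be $\Met_M$, where $\eta$ now acts by adding $\Td(\ov T_M)^{-1}\eta$. Structures $\ov T_M$ and $\ov T_{M'}$ induce $\ov T_f$, compatibly with composition, and $f_*$ becomes a morphism over the ordinary direct image of currents. We identify the functors $H_M$ for different $\ov T_M$ by means of $\mathrm{id}_*$; this is consistent by (T-2).

\begin{theor}\label{metrics}
There are determinant functors $H_X$ with group $\tD(X)$, for all real varieties $X$, and morphisms $f_*:H_X\to H_{X'}\circ Rf_*$ over the direct image of currents, for all proper $f:X\to X'$, which are compatible with composition and extend the above. This system is unique up to unique isomorphism.
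\end{theor}

\begin{proof}
Let $\mathcal B$ be the category of proper maps $\pi:M\to X$ with $M$ a quasi-projective manifold. Its morphisms are projective. It satisfies the hypothesis of Lemma \ref{descent}, by Chow's lemma, resolution of singularities and noetherian induction. Extend the group of each $H_M$ along $\pi_*:\tD(M)\to\tD(X)$. By (T-2) this gives a compatible family, which descends to a functor $H_X$ with morphisms $\pi_*:H_M\to H_X\circ R\pi_*$. The full faithfulness in the lemma reads as follows.
\begin{description}
\item[(U)] To give a morphism $H_X\to H'$ over $\alpha$ is to give morphisms $H_M\to H'\circ R\pi_*$ over $\alpha\pi_*$ which commute with the direct images in $\mathcal B$.
\end{description}
If $X$ is a manifold, every $\pi$ is projective, so the functor already defined solves the same descent problem, and we take it for $H_X$. For $f$ proper, define $f_*$ by (U) and the rule $f_*\pi_*=(f\pi)_*$. The remaining assertions follow from the uniqueness in (U).
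\end{proof}

We call the elements of $H_X(F)$ \emph{metrics} on $F$. For instance, let $\nu:M\to X$ be the normalization of a reduced curve. Hermitian metrics on $T_M$ and on the finite-dimensional space $\nu_*\OO_M/\OO_X$ determine a metric on $\OO_X$. If $h$ and $h'$ are metrics on $F$ and $Rf_*F$, then $h'-f_*h\in\tD(X')$ is their \emph{torsion current}.

Property (U) extends three operations from manifolds to all real varieties, compatibly with the maps $\pi_*$. The required compatibilities are (T-1), (T-3) and (T-4) respectively.
\begin{description}
\item[-] The curvature $\omega:H_X(F)\to D(X)$, over $dd^c$. On a manifold it is $\Td(\ov T_M)\ch(m)$. Thus $dd^c(h'-f_*h)=\omega(h')-f_*\omega(h)$.
\item[-] The product $h\mapsto\ov U\otimes h$ with a hermitian bundle, over $\eta\mapsto\ch(\ov U)\eta$.
\item[-] The pull-back $g^*$ by a smooth morphism with a metric on $T_g$, over $\eta\mapsto\Td(\ov T_g)g^*\eta$. On manifolds it is the usual one, the tangent bundle of the source having the composite structure.
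\end{description}

\begin{defin}
For a scheme $X$, the group $\aG(X)$ is generated by the group $\tD(X)$, whose elements are written $a(\eta)$, and by the isomorphism classes of pairs $(F,h)$, with $F$ a coherent sheaf and $h$ a metric on $F_\R$. The relations are:
\begin{description}
\item[-] $(F,h+\eta)=(F,h)+a(\eta)$;
\item[-] $(F,h'+h'')=(F',h')+(F'',h'')$ for every exact sequence $0\to F'\to F\to F''\to0$.
\end{description}
\end{defin}

Write $H_X$ also for the functor $F\mapsto H_{X_\R}(F_\R)$ on $X$. An extension of a homomorphism $\alpha:\tD(X)\to A$ to $\aG(X)$ is the same thing as a morphism over $\alpha$ from $H_X$ to the trivial functor. By (D-1) we may therefore use complexes in place of sheaves, and
$$
g_*((F,h)+a(\eta))=(Rg_*F,g_*h)+a(g_*\eta)
$$
makes $\aG$ a covariant functor for proper morphisms. Taking $A=\Q/\Z$ in (D-2), we obtain an exact sequence
$$
G_1(X)\stackrel{\rho}{\longrightarrow}\tD(X)\stackrel{a}{\longrightarrow}\aG(X)\longrightarrow G_0(X)\longrightarrow0 .
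$$
If $X_\Q$ is smooth and $\ov T_X$ has been chosen, each hermitian bundle has a class in $\aG(X)$.

\begin{lemma}\label{gen}
The space $\aG(X)_\Q$ is spanned by $a(\tD(X))$ and the classes $\pi_*\ov\OO_Y$, where $\pi:Y\to X$ is proper and $Y$ is a test scheme.
\end{lemma}

\begin{proof}
The group $G_0(X)$ is generated by the $[\OO_V]$ with $V$ integral. If $\pi$ is an alteration of $V$ of degree $e$, then $\pi_*[\OO_Y]-e[\OO_V]$ is supported in smaller dimension. Conclude by induction.
\end{proof}

\section{The statement}

We first recall the graph construction \cite[18.1]{Fulton}, keeping track of metrics. Let $X\subset P$ be closed and let $q:W\to P$ be proper. Let $\ov E$ be a bounded complex of hermitian bundles on $W$, with differentials $d_i:E_i\to E_{i-1}$, exact off $q^{-1}X$. Let $\GG$ be the product over $W$ of the Grassmannians of subbundles $\xi_i\subset E_i\oplus E_{i-1}$ of rank $\rk E_i$, and let $\varpi:\GG\to P$ be the projection. Give the $\xi_i$ the induced metrics and put $\ov\xi=\sum(-1)^i\ov\xi_i$.

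The graphs of the maps $\lambda d_i$ embed $W\times\mathbb A^1$ in $\GG\times\PP^1$. For $V\subset W$ integral, let $\wt V$ be the closure of $V\times\mathbb A^1$, and let $\spe[V]$ be the cycle of its fibre at $\lambda=\infty$. For a chain $c$ on $\GG$, let $c_X$ be the sum of its terms which lie over $X$. The \emph{localized arithmetic Chern character} of a cycle $z$ on $W$ is
$$
\ach_X(\ov E)\cap z=\varpi_*\big(\ach(\ov\xi)\cap\spe(z)_X\big)\in\aCH_\cdot(X)_\Q .
$$

An \emph{ambient scheme} is a regular scheme $P$, flat over $\Z$, with a hermitian structure on $T_{P_\R}$. If $X$ is l.c.i. over $\Z$, then $T_X$ denotes the dual of its cotangent complex, which is perfect.

\begin{theor}[arithmetic Riemann-Roch theorem]\label{main}
There is a unique family of homomorphisms $\atau:\aG(X)\to\aCH_\cdot(X)_\Q$, indexed by the separated schemes of finite type over $\Z$, such that:
\begin{description}
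\item[(i)] $\atau\circ a=a$, and $\atau\circ g_*=g_*\circ\atau$ for every proper morphism $g$;
\item[(ii)] if $X$ is regular and $\ov U$ is a hermitian bundle, then $\atau(\ov U)=\aTd(\ov T_X)\,\ach(\ov U)\cap[X]$.
\end{description}
It has the following further properties.
\begin{description}
\item[(iii)] $\atau(\ov U\otimes x)=\ach(\ov U)\cap\atau(x)$ for every $X$, every hermitian bundle $\ov U$ and every $x\in\aG(X)$.
\item[(iv)] The map $\atau$ lifts $\tau$, and it induces an isomorphism $\aG(X)_\Q\simeq\aCH_\cdot(X)_\Q$.
\item[(v)] Let $X$ be closed in an ambient scheme $P$. A resolution $\ov E$ of $F$ by hermitian bundles on $P$ determines a metric $h(\ov E)$ on $F_\R$, and
$$
\atau(F,h(\ov E))=\aTd(\ov T_P)\cap\big(\ach_X(\ov E)\cap[P]\big).
$$
\item[(vi)] Let $X$ be regularly immersed in $P$. A hermitian metric on the normal bundle determines $\ov T_X$ and a metric $h_X$ on $\OO_{X_\R}$, and
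$$
\atau(\OO_X,h_X)=\aTd(\ov T_X)\cap[X].
$$
If $X_\Q$ is smooth, then $(\OO_X,h_X)=\ov\OO_X$, and the formula holds for $\ov\OO_X$ with any choice of $\ov T_X$.
\item[(vii)] If $g$ is flat, l.c.i., quasi-projective and smooth over $\Q$, then $\atau(g^*x)=\aTd(\ov T_g)\cap g^*\atau(x)$.
\end{description}
\end{theor}

The metrics $h(\ov E)$ and $h_X$ are defined in \S\ref{general}. They depend only on the data over $\R$. Every metric on $F_\R$ differs from $h(\ov E)$ by a current on $X(\CC)$, so (v) computes $\atau$ on all quasi-projective schemes.

When the singularities are confined to finite places, (i) and (T-5) give a formula with the classical torsion form.

\begin{cor}
Let $g:Y\to B$ be proper, with $B_\Q$ smooth and $g_\Q$ smooth and projective. Choose a K\"ahler metric $h_Y$ and a structure $\ov T_B$, and let $\ov T_Y$ be the composite of $\ov T_g$ and $\ov T_B$. Let $F$ be a coherent sheaf such that $F_\Q$ is locally free and $g$-acyclic, with a hermitian metric $h^F$. Then
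$$
\sum_i(-1)^i\,\atau(R^ig_*F,h_{L^2})-a\big(\Td(\ov T_B)\,T(h_Y,h^F)\big)=g_*\atau(F,h^F).
$$
\end{cor}

If $Y$ and $B$ are regular, we recover (\ref{grs}) by using (ii) and dividing by $\aTd(\ov T_B)$.

Now let $X$ be any proper scheme over $\Z$. A metric on a complex over $\Spec\R$ is a norm on its determinant. So a metric $h$ on $F_\R$ and a hermitian line bundle $\ov L$ define norms on the lines $\det R\Gamma(X,L^n\otimes F)_\R$. By (T-5) these extend the Quillen norms. Properties (i)--(iii) give an exact Hilbert polynomial.

\begin{cor}
For every proper scheme $X$ and every $n\in\Z$,
$$
\widehat{\deg}\,\det R\Gamma(X,L^n\otimes F)=\sum_{p\ge0}\frac{n^p}{p!}\,\widehat{\deg}\big(\widehat c_1(\ov L)^p\cap\atau_p(F,h)\big),
$$
where $\atau_p$ is the component in $\aCH_p(X)_\Q$.
\end{cor}

\section{The Proof}

In the first subsection we construct Bott-Chern currents for the localized Chern character. They turn hermitian resolutions on $P$ into a determinant functor $H^P_X$, on which formula (v) can serve as a definition. It remains to identify $H^P_X$ with $H_X$. In the second subsection we do so for smooth $X$, and we show by a deformation with two parameters that the identification commutes with closed immersions. In the third we show that it commutes with projections of relative projective spaces. In the fourth, descent extends it to all $X$, and the theorem follows, apart from the bijectivity of $\atau$. This is proved in the last subsection.

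\subsection{Bott-Chern currents with supports}

We keep the notation of the beginning of Section 3. All constructions take place over $\R$, except that statements about $\aCH$ refer to data defined over $\Z$. We write $\ov E=(E,k)$.

For $c=(V,\sigma)\in C_n(W)$, let $\{\lambda,c\}$ be the chain $(\wt V,\{\lambda,\sigma\})$ on $\GG\times\PP^1$. As in \cite{Rost}, we extend $\spe$ to chains by the formula
\begin{equation}\label{homotopy}
d\{\lambda,c\}=c-\spe(c)-\{\lambda,dc\},
\end{equation}
where $c$ lies in $\lambda=0$ and $\spe(c)$ lies in $\lambda=\infty$. Applying $d$ gives $d\spe=\spe d$. Also, $\spe$ commutes with proper direct images. For $\phi\in C_1(W)$ put
$$
r_k(\phi)=\varpi_*\big(\ch(\ov\xi)\,\ell(\spe(\phi)_X)\big)\in\tD(X).
$$

\begin{lemma}\label{r}
For $\sigma\in C_2(W)$ and $\phi\in C_1(W)$,
$$
r_k(d\sigma)=0,\qquad \ach_X(\ov E)\cap d\phi=a(r_k(\phi)).
$$
Both $r_k$ and $\ach_X(\ov E)\cap$ vanish on chains along whose support $E$ is exact.
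\end{lemma}

\begin{proof}
Let $\GG_s\subset\GG$ be the closed set where $\xi_i=K_i\oplus K_{i-1}$ for some subspaces $K_i\subset E_i$. These sums are orthogonal, so $\ch(\ov\xi)$ and $\ach(\ov\xi)$ vanish on $\GG_s$. Where $E$ is exact, the graph of $\lambda d_i$ extends to $\lambda=\infty$, with value $\ker d_i\oplus\ker d_{i-1}$. This proves the last assertion. It also shows that $\spe(c)-\spe(c)_X$ is supported in $\GG_s$ for every chain $c$. Hence so is $d(\spe(c)_X)-\spe(dc)_X$. The two formulas now follow from $\ell\circ d=0$ and from the defining relations of $\aCH$, both applied on $\varpi^{-1}X$.
\end{proof}

The operators $r_k$ and $\ach_X(\ov E)\cap$ have the following formal properties. They satisfy the projection formula for proper maps $W'\to W$. They commute with taking the product with $\PP^n$. They commute with enlarging $X$, since the additional terms lie in $\GG_s$. They are additive for orthogonal sums, as one sees by computing on the product of the two spaces $\GG$. Finally, replacing $\ov E$ by $\ov U\otimes\ov E$ amounts to replacing $\ov\xi$ by $\ov U\otimes\ov\xi$.

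We give $\OO(-\infty)$ on $\PP^1$, with coordinate $v$, the metric $\|1\|^2=1+|v|^2$. It is trivialized isometrically by $1$ at $v=0$ and by $1/v$ at $v=\infty$. The symmetry $v\mapsto1/v$ shows that
\begin{equation}\label{fs}
\int_{\PP^1}\log|v|^2\,c_1(\ov\OO(\pm\infty))=0.
\end{equation}

Let $z$ be a cycle on $W$, and let $\{v,z\}$ be the chain given by the function $v$ on $z\times\PP^1$. For two metrics $k,k'$ on $E$, choose a metric $\wt k$ on the pull-back of $E$ to $W\times\PP^1$, equal to $k$ at $0$ and to $k'$ at $\infty$. Put $\beta(k,k')=r_{\wt k}\{v,z\}$. This vanishes if $\wt k$ is constant, by the projection formula. For any hermitian complex on $W\times\PP^1\times\PP^1$, exact away from $X$, Lemma \ref{r} gives
\begin{equation}\label{square}
r(d\{u,v,z\})=0 .
\end{equation}
In words, the contributions of the four edges $u,v\in\{0,\infty\}$ cancel. Metrics on the edges which agree at the corners extend to the whole product. Hence $\beta$ does not depend on $\wt k$, and $\beta(k,k'')=\beta(k,k')+\beta(k',k'')$.

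\begin{defin}
The $\tD(X)$-torsor $\Gamma(E,z)$ is the set of pairs $(k,\eta)$, $\eta\in\tD(X)$, modulo $(k,\eta)=(k',\eta+\beta(k,k'))$. Over $\Z$ we put $\cl(k,\eta)=\ach_X(E,k)\cap z+a(\eta)$.
\end{defin}

This torsor is $\Q$-linear in $z$, with $\Gamma(E,0)=\tD(X)$. For $b:W'\to W$ proper we have $\Gamma(b^*E,z')=\Gamma(E,b_*z')$. If $E$ is exact along $z$, the element $(k,0)$ is independent of $k$, and we call it $0$. A chain $\phi$ with $d\phi=z-z'$ gives an isomorphism
$$
\phi_\#:\Gamma(E,z)\to\Gamma(E,z'),\qquad(k,\eta)\mapsto(k,\eta+r_k(\phi)).
$$
It is well defined because $r_{\wt k}(d\{v,\phi\})=0$. It depends only on $\phi$ modulo $dC_2(W)$.

\begin{lemma}\label{det}
The torsors $\Gamma(E,z)$ form a determinant functor of $E$. The maps $\phi_\#$ and $\cl$ are morphisms, and $\cl\circ\phi_\#=\cl$.
\end{lemma}

\begin{proof}
We use the transgression of \cite[f)]{BGS1}. For an exact sequence $0\to E'\to E\to E''\to0$, consider $\wt E=E+E'(\infty)\subset E(\infty)$ on $W\times\PP^1$. It restricts to $E$ at $0$ and to $E'\oplus E''$ at $\infty$. The isomorphism $\{v,z\}_\#$ and orthogonal sums define the sum map.

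If the sequence splits, then $\wt E=E'(\infty)\oplus E''$, and by (\ref{fs}) the sum map is the orthogonal sum. This gives commutativity. For $E^1\subset E^2\subset E$, apply (\ref{square}) to $E+E^2(\infty_u)+E^1(\infty_u+\infty_v)$. Its restrictions to the edges are the transgressions of the four exact sequences concerned, apart from summands $E/E^2$ and $E^1(\infty_u)$ which contribute zero. This gives associativity.

On exact complexes the functor is trivialized by $0$. By the fibration theorem \cite[Th. 1.6.4]{Wald} it is therefore a determinant functor with respect to quasi-isomorphisms. The map $\phi_\#$ preserves $0$, and it preserves sums because $r(d\{v,\phi\})=0$ for $\wt E$. The assertions on $\cl$ follow from Lemma \ref{r}.
\end{proof}

For a manifold lying over $X$ no localization is needed, and we can compare with ordinary metrics.

\begin{lemma}\label{bracket}
Let $b:M\to W$ be proper, with $M$ a manifold and $qb(M)\subset X$. There is a morphism $m\mapsto\langle m\rangle$ from $\Met_M(b^*E)$ to $\Gamma(E,b_*[M])$, over $(qb)_*$, with the following properties.
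\begin{description}
\item[(a)] If $b^*E$ is exact, the zero metric goes to $0$.
\item[(b)] Let $t$ be a rational function on $M$ whose divisor $\sum n_iM_i$ has smooth components. Suppose that $m$ and $\log|t|^2$ have disjoint wave front sets. Then
$$
(M,t)_\#\Big(\sum n_i\langle m|_{M_i}\rangle\Big)=(qb)_*\big(\log|t|^2\,\ch(m)\big).
$$
\item[(c)] If $b$ comes from a test scheme, then $\cl\langle m\rangle=(qb)_*\ach(b^*E,m)$.
\end{description}
\end{lemma}

\begin{proof}
We may assume that $W=M$, so that all of $\GG$ lies over $X$. For a cycle $z$ put $\theta_k(z)=\varpi_*(\ch(\ov\xi)\,\ell\{\lambda,z\})$. Applying $\ell$ to (\ref{homotopy}) gives
\begin{equation}\label{theta}
q_*(\ch(E,k)\,\ell(\phi))=r_k(\phi)+\theta_k(d\phi).
\end{equation}
Define $\langle k+\eta\rangle=(k,\theta_k[M]+q_*\eta)$. Ordinary Bott-Chern classes are the integrals $\int_{\PP^1}\ch(\wt E,\wt k)\log|v|^2$. So (\ref{theta}), on $M\times\PP^1$ and for $\phi=\{v,[M]\}$, shows that this map is well defined and preserves sums.

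If $E$ is exact, then $\wt M=M\times\PP^1$. The class of the form $\int_{\PP^1}\ch(\ov\xi)\log|\lambda|^2$ is functorial, and its $dd^c$ is $\ch(E,k)$. By (\ref{fs}) it vanishes for orthogonally split complexes. These properties characterize the Bott-Chern class \cite[f)]{BGS1}. This proves (a), and with it the compatibility with quasi-isomorphisms.

For $m=k$, assertion (b) is (\ref{theta}). For the current $\eta$, use that $\eta\,dd^c\log|t|^2$ and $\log|t|^2dd^c\eta$ agree modulo $\partial$ and $\ov\partial$; the products exist by the hypothesis on wave front sets. Assertion (c) follows by applying $\ach(\ov\xi)\cap$ to the relation $\dv\lambda=a(\log|\lambda|^2)$ on $\wt M$.
\end{proof}

Now let $P$ be a manifold with a structure $\ov T_P$, and let $X\subset P$ be any closed subscheme. Using (D-1), define a determinant functor on $X$ by
$$
H^P_X(F)=\Gamma(E,[P]),
$$
where $E$ resolves $F$ on $P$, and $\eta\in\tD(X)$ acts by adding $\Td(\ov T_P)^{-1}\eta$. If the data come from an ambient scheme, put
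$$
\atau^P(\gamma)=\aTd(\ov T_P)\cap\cl(\gamma).
$$
This is a morphism over $a$ to the trivial functor with group $\aCH_\cdot(X)_\Q$. A closed immersion $j:Y\to X$ induces a morphism $j_*:H^P_Y\to H^P_X\circ j_*$, given by $(k,\eta)\mapsto(k,j_*\eta)$. It commutes with $\atau^P$.

\subsection{The case of closed immersions}

Let $i:X\to P$ be a regular immersion with normal bundle $N$. Let $W_X$ be the blow-up of $P\times\PP^1$ along $X\times\infty$, and let $t$ be the coordinate on $\PP^1$. The fibre $t=\infty$ is the sum of the projective completion $Z_X$ of $N$ and of the blow-up of $P$ along $X$. The subscheme $X\times\PP^1\subset W_X$ misses the latter, and meets $Z_X$ in the zero section $s_X$. Its normal bundle is $N\otimes\OO(-\infty)$.

For $F$ perfect on $X$, let $\wt E$ be a resolution on $W_X$ of the pull-back of $F$ to $X\times\PP^1$. It resolves $F$ on $P=\{t=0\}$, it resolves $s_{X*}F$ on $Z_X$, and it is exact on the blow-up of $P$. So the chain $(W_X,t)$ gives an isomorphism
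\begin{equation}\label{deform}
H^P_X(F)\simeq\Gamma(\wt E,[Z_X]).
\end{equation}

Suppose that $X$ is a manifold, with a structure $\ov T_X$. Then $T_{s_X}=N[-1]=T_i$ has an induced hermitian structure. We define
$$
\kappa_X:H_X\to H^P_X
$$
by letting $\kappa_X(m)$ correspond to $\langle s_{X*}m\rangle$ under (\ref{deform}). This is a composite of morphisms of determinant functors. It lies over the identity, because $\Td(\ov T_i)\Td(\ov T_X)^{-1}=\Td(\ov T_P)^{-1}$. So it is an isomorphism.

\begin{prop}\label{immersion}
If $j:Y\to X$ is a closed immersion of closed submanifolds of $P$, then $\kappa_Xj_*=j_*\kappa_Y$. In particular $\kappa_X$ is independent of $\ov T_X$.
\end{prop}

\begin{proof}
By equivariance it suffices to treat a smooth metric $m$ on a complex $F$ over $Y$. Let $W$ be the deformation to the normal cone of $Y\times\PP^1\subset W_X$, with parameter $u$. It is a manifold, with a closed immersion $\iota:Y\times\PP^1\times\PP^1\to W$. Let $\wt E$ resolve the direct image by $\iota$ of the pull-back of $F$.

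The divisor $u=0$ is $W_X$, and the divisor $t=0$ is $W_Y$. The divisor $t=\infty$ contains the deformation space $S_1$ of $Y\subset Z_X$. The divisor $u=\infty$ contains the exceptional divisor $S_2$. Both $S_1$ and $S_2$ are smooth and lie over $X$, and $\wt E$ is exact on the other components of these two divisors. Therefore
\begin{equation}\label{tame}
d(W,\{t,u\})=(W_Y,u)-(W_X,t)-(S_1,u)+(S_2,t)+\phi_0,
\end{equation}
where $\wt E$ is exact along $\phi_0$. With $C=S_1\cap S_2$, we have
$$
\dv_{S_1}u=Z_X-C-C',\qquad \dv_{S_2}t=Z_Y-C,
$$
where $C'$ is the blow-up of $Z_X$ along $Y$. It misses the image of $\iota$.

The normal bundle of $\iota$ is an extension of $N_{X/P}(-\infty_t-\infty_u)$ by $N_{Y/X}(-\infty_u)$. Give it the structure induced by those of these two bundles, and let $\mu$ be the direct image by $\iota$ of the pull-back of $m$. The submanifolds $S_1$, $S_2$, $Z_X$, $Z_Y$, $C$, $C'$ are transverse to $\iota$. By (T-4) and (T-2),
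$$
\mu|_{Z_X}=s_{X*}j_*m,\qquad\mu|_{Z_Y}=s_{Y*}m,
$$
and $\mu|_{C'}$ is the zero metric. Hence the difference between $\kappa_X(j_*m)$ and $j_*\kappa_Y(m)$ in $\Gamma(\wt E,[P])$ is
$$
\big((W_Y,u)-(W_X,t)\big)_\#\big(\langle\mu|_{Z_X}\rangle-\langle\mu|_{Z_Y}\rangle\big).
$$
By (\ref{tame}) we may replace this chain by $(S_1,u)-(S_2,t)-\phi_0$, and $\phi_0$ contributes nothing. Add and subtract $\langle\mu|_C\rangle$, and note that $\langle\mu|_{C'}\rangle=0$. Lemma \ref{bracket}(b) applies on $S_1$ and on $S_2$, because the wave front set of $\mu$ is conormal to the image of $\iota$, on which $(t,u)$ is a submersion. The difference is thus
$$
q_*\big(\log|u|^2\,\ch(\mu|_{S_1})\big)-q_*\big(\log|t|^2\,\ch(\mu|_{S_2})\big).
$$
By (T-1), each of the two currents $\ch(\mu|_{S_1})$, $\ch(\mu|_{S_2})$ is the direct image of a form on $Y\times\PP^1$ of the shape $\alpha+\alpha'\,c_1(\ov\OO(-\infty))$, with $\alpha$ and $\alpha'$ pulled back from $Y$. Both terms vanish by (\ref{fs}).
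\end{proof}

We return to an arbitrary regular immersion $X\subset P$. Give $N$ a hermitian metric or, if $X$ is smooth, any hermitian structure. Write $[X]=\sum e_\nu\pi_{\nu*}[X_\nu]$, where $e_\nu\in\Q$ and each $X_\nu$ is a manifold, proper and generically finite over a component of $X$. Let $s_\nu$ be the zero section of $Z_\nu=Z_X\times_XX_\nu$. For a hermitian bundle $\ov U$ on $X$, define by (\ref{deform})
$$
\epsilon(\ov U)=\sum e_\nu\,\langle s_{\nu*}\pi_\nu^*\ov U\rangle\in H^P_X(U).
$$

\begin{prop}\label{lci}
The element $\epsilon(\ov U)$ is independent of the $X_\nu$, and it equals $\kappa_X(\ov U)$ if $X$ is a manifold. If the data come from a regular immersion in an ambient scheme, then
$$
\atau^P(\epsilon(\ov U))=\aTd(\ov T_X)\,\ach(\ov U)\cap[X].
$$
\end{prop}

\begin{proof}
Let $X_1\to X_2$ be a proper generically finite map of degree $e$ between such manifolds. The induced map $b:Z_1\to Z_2$ is transverse to $s_2$. So $s_{1*}\pi_1^*\ov U=b^*s_{2*}\pi_2^*\ov U$ by (T-4). Moreover $b_*b^*\eta=e\eta$ for smooth forms $\eta$, hence by continuity for currents with wave front set conormal to $s_2$. Thus the bracket for $X_1$ is $e$ times the bracket for $X_2$. Any two choices have a common refinement, so the independence follows. If $X$ is smooth, take its components for the $X_\nu$.

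Over $\Z$, take test schemes for the $X_\nu$. By (T-6), or by the classical Riemann-Roch theorem if $X_\nu$ lies over a finite field,
$$
\ach(s_{\nu*}\pi_\nu^*\ov U)=s_{\nu*}\big(\aTd(\pi_\nu^*\ov N)^{-1}\ach(\pi_\nu^*\ov U)\big).
$$
Lemmas \ref{det} and \ref{bracket}(c) then give $\cl(\epsilon(\ov U))=\aTd(\ov N)^{-1}\ach(\ov U)\cap[X]$. Multiply by $\aTd(\ov T_P)$.
\end{proof}

\subsection{The case of relative projective spaces}

Let $X\subset P$ be any closed subscheme, and let $p:\PP^n_X\to X$ be the projection. We use Fubini-Study metrics on $\PP^n$ and the product structure on $\PP^n_P$. For $0\le l\le n$, let $\ov\Lambda_l$ be $H^0(\PP^n_\Z,\OO(l))$, with a hermitian metric which represents the direct image of $\ov\OO(l)$ in $\Met_{\Spec\R}$. Such a metric is obtained by rescaling any given one.

The formal properties of $r_k$ give morphisms of determinant functors
$$
\ov\OO(l)\boxtimes(k,\eta)=\big(\ov\OO(l)\boxtimes k,\ \ch(\ov\OO(l))\,p^*\eta\big),\qquad
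\ov\Lambda_l\otimes(k,\eta)=\big(\ov\Lambda_l\otimes k,\ \rk(\Lambda_l)\,\eta\big).
$$
We have $\int_{\PP^n}\ch(\OO(l))\Td(\PP^n)=\rk\Lambda_l$. Hence, by (D-3), there is a unique morphism
$$
p_*:H^{\PP^n_P}_{\PP^n_X}\to H^P_X\circ Rp_*
$$
over the direct image of currents such that
\begin{equation}\label{proj}
p_*(\ov\OO(l)\boxtimes\gamma)=\ov\Lambda_l\otimes\gamma\qquad(0\le l\le n).
\end{equation}
By uniqueness, $p_*$ commutes with the maps $j_*$, and the projections along two different projective spaces commute. So $p_*$ is also defined for products of projective spaces.

\begin{prop}\label{projection}
If $X$ is a manifold, then $p_*\kappa_{\PP^n_X}=\kappa_Xp_*$. If $X$ is any closed subscheme of an ambient scheme, then $\atau^Pp_*=p_*\atau^{\PP^n_P}$.
\end{prop}

\begin{proof}
By (D-3), both identities may be checked on external products with $\ov\OO(l)$. The deformation space of $\PP^n_X\subset\PP^n_P$ is $\PP^n\times W_X$. So (T-3) and (T-4) show that $\kappa$ commutes with $\ov\OO(l)\boxtimes$ and with $\ov\Lambda_l\otimes$. They also show that the direct image of Theorem \ref{bfl} satisfies (\ref{proj}). This proves the first identity.

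For the second, put $\alpha=\aTd(\ov T_{\PP^n})\,\ach(\ov\OO(l))\in\aCH{}^\cdot(\PP^n_\Z)_\Q$. By (T-6), its direct image on $\Spec\Z$ is $\ach(\ov\Lambda_l)$. Therefore
$$
p_*(\alpha\cap p^*\beta)=\ach(\ov\Lambda_l)\cap\beta\qquad\text{for all }\beta\in\aCH_\cdot(X)_\Q.
$$
Indeed, it is enough to check this for currents and for fundamental classes of test schemes. For a flat test scheme it is flat base change, and in the two other cases both sides are $\rk(\Lambda_l)\beta$. Now
$$
p_*\atau^{\PP^n_P}(\ov\OO(l)\boxtimes\gamma)=p_*(\alpha\cap p^*\atau^P(\gamma))=\ach(\ov\Lambda_l)\cap\atau^P(\gamma)=\atau^P(\ov\Lambda_l\otimes\gamma),
$$
as required.
\end{proof}

\subsection{The general case}\label{general}

Let $X$ be any closed subscheme of a manifold $P$. Let $\pi:M\to X$ be proper, with $M$ a quasi-projective manifold. An immersion of $M$ in a product $\Pi$ of projective spaces gives a closed immersion $j:M\to\Pi\times X$. Put
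$$
\kappa_\pi=p_*\,j_*\,\kappa_M:H_M\to H^P_X\circ R\pi_*,
$$
where $\kappa_M$ refers to the ambient manifold $\Pi\times P$.

\begin{prop}\label{compare}
The morphism $\kappa_\pi$ is independent of the immersion. There is a unique isomorphism $\kappa_X:H_X\to H^P_X$ such that $\kappa_X\pi_*=\kappa_\pi$ for all $\pi$. For a manifold $X$ it is the one already defined.
\end{prop}

\begin{proof}
Let $f:M'\to M$ be proper, with $M'$ a manifold immersed in $\Pi'$. Factor $f$ into a closed immersion $j':M'\to\Pi'\times M$ and the projection $p'$. By Propositions \ref{immersion} and \ref{projection},
$$
\kappa_\pi f_*=p_*j_*\kappa_M\,p'_*j'_*=p_*j_*p'_*j'_*\kappa_{M'}=p_*p'_*(1\times j)_*j'_*\kappa_{M'}.
$$
The right side is $\kappa_{\pi f}$, computed with the immersion in $\Pi'\times\Pi$. Taking $f=\mathrm{id}$ and exchanging $\Pi$ and $\Pi'$ gives the independence. The same equality then shows that $\kappa_\pi f_*=\kappa_{\pi f}$. Property (U) now provides $\kappa_X$. It lies over the identity of $\tD(X)$, so it is an isomorphism. If $X$ is a manifold, the earlier $\kappa_X$ satisfies $\kappa_X\pi_*=\kappa_\pi$ by the same two propositions.
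\end{proof}

The metrics in Theorem \ref{main} are defined by
$$
h(E,k)=\kappa_X^{-1}(k,0),\qquad h_X=\kappa_X^{-1}(\epsilon(\ov\OO_X)).
$$

We can now construct $\atau$. Suppose first that $X$ is closed in an ambient scheme $P$. The morphism $\atau^P\kappa_X$ defines a homomorphism $\atau$ on $\aG(X)$ with $\atau a=a$. Let $\pi:Y\to X$ be proper, with $Y$ a test scheme, and let $\ov U$ be a hermitian bundle on $Y$. Factor $\pi$ through a closed immersion $j:Y\to\PP^n_X$. Then $Y\to\PP^n_P$ is a regular immersion. Propositions \ref{compare}, \ref{projection} and \ref{lci} give, in this order,
\begin{equation}\label{key}
\atau(\pi_*\ov U)=\atau^P(p_*j_*\kappa_Y\ov U)=\pi_*\atau^{\PP^n_P}(\kappa_Y\ov U)=\pi_*\big(\aTd(\ov T_Y)\,\ach(\ov U)\big).
\end{equation}
By Lemma \ref{gen}, it follows that $\atau$ is independent of $P$, and that it commutes with proper morphisms between schemes which have such an embedding.

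Now let $X$ be arbitrary. By Chow's lemma, the quasi-projective schemes $Y$ which are proper over $X$ satisfy the hypothesis of Lemma \ref{descent}. The maps $\pi_*\atau$ form a compatible family of morphisms from the $H_Y$ to the trivial functor with group $\aCH_\cdot(X)_\Q$. They descend to a morphism on $H_X$ over $a$. This is a homomorphism $\atau$ on $\aG(X)$, for which the outer terms of (\ref{key}) are again equal.

Conditions (i) and (ii) force this equality, so uniqueness follows from Lemma \ref{gen}. Conversely, (\ref{key}) gives (i) and (iii) on the generators of that lemma. It also shows that $\atau$ lifts $\tau$, since $\tau$ is covariant and $\tau(\OO_Y)=\Td(T_Y)\cap[Y]$ on test schemes. Assertion (v) holds by construction, and (vi) is Proposition \ref{lci}. Assertion (ii) is the case $P=X$ of that proposition if $X$ is flat, and it is the classical formula for $\tau$ over a finite field.

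For (vii), let $g:X'\to X$ be as in the statement. The formula is clear for $x=a(\eta)$, so let $x=\pi_*\ov\OO_Y$. The scheme $Y'=X'\times_XY$ is quasi-projective and l.c.i. over $\Z$, and smooth over $\Q$. Let $\pi'$ and $g'$ be its projections to $X'$ and $Y$. Then $g^*x=\pi'_*\ov\OO_{Y'}$, and by (i) and (vi),
$$
\atau(g^*x)=\pi'_*\big(\aTd(\pi'^*\ov T_g)\,\aTd(g'^*\ov T_Y)\cap g'^*[Y]\big)=\aTd(\ov T_g)\cap g^*\atau(x).
$$

\subsection{Bijectivity}

Let $\Fil_n\subset\aG(X)_\Q$ be spanned by the $a(\tD_p(X))$ with $p\le n$, and by the images of the $\aG(V)$ with $V\subset X$ closed of dimension at most $n$. This filtration is finite and is preserved by direct images. The map $\atau$ sends $\Fil_n$ into $\bigoplus_{p\le n}\aCH_p(X)_\Q$.

Let $V\subset X$ be integral of dimension $n$. Then $\tD_p(V)=0$ for $p\ge n$. So the image $\psi[V]$ of $(\OO_V,h)\in\aG(V)$ in $\Fil_n/\Fil_{n-1}$ is independent of $h$. Together with $a$, this defines a map $\psi$ on pairs $(z,\eta)$ of degree $n$. By d\'evissage, $\psi$ is onto $\Fil_n/\Fil_{n-1}$ and commutes with direct images. The top term of $\tau(\OO_V)$ is $[V]$, so $\atau_n\psi(z,\eta)$ is the class of $(z,\eta)$ in $\aCH_n(X)_\Q$. It is therefore enough to prove that
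\begin{equation}\label{psi}
\psi(\dv f,-\log|f|^2)=0
\end{equation}
for every non-zero rational function $f$ on an integral $V$ of dimension $n+1$. Indeed, $\psi$ is then inverse to the graded map of $\atau$.

After an alteration, we may assume that $X=V$ is a test scheme and that $\dv f=\sum n_iD_i$ has regular components. Let $j:D\to V$ be a regular divisor, possibly empty. Give $L=\OO(D)$ a metric, and let $s$ be its canonical section. We claim that
\begin{equation}\label{divisor}
\ov\OO_V-\ov L^{-1}\equiv\psi(D,-\log\|s\|^2)\pmod{\Fil_{n-1}}.
\end{equation}
The complex $\ov L^{-1}\to\ov\OO_V$ gives $j_*\OO_D$ a metric, which we write $j_*\ov\OO_D+\eta$. Let $\eta^0$ be the component of $\eta$ of bidegree $(0,0)$; the other components lie in $\Fil_{n-1}$. By (T-1), $c_1(\ov L)=\delta_D+dd^c\eta^0$. Thus $\eta^0+\log\|s\|^2$ is pluriharmonic, hence smooth. Off $D$, the metric $j_*\ov\OO_D$ is zero by (T-4), so there $\eta^0$ is the Bott-Chern function $-\log\|s\|^2$ of the complex. Hence $\eta^0=-\log\|s\|^2$ everywhere, which proves (\ref{divisor}).

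For any hermitian line bundle, multiplication by $1-\ov L$ maps $\Fil_p$ into $\Fil_{p-1}$: it lowers the dimension of supports in $G_0$ and the bidimension of currents. Since $\ov\OO_V\in\Fil_{n+1}$, the left side of (\ref{divisor}) is additive in $\ov L$ modulo $\Fil_{n-1}$. Choose metrics on the $L_i=\OO(D_i)$. Add the empty divisor $D_0$, with $n_0=1$, and choose the metric on $L_0$ so that $\prod\|s_i\|^{n_i}=|f|$. Then $\bigotimes\ov L_i^{\,n_i}$ is isometrically trivial. Summing (\ref{divisor}) with the coefficients $n_i$ gives (\ref{psi}). This proves (iv) and completes the proof of Theorem \ref{main}. \qed

\end{document}
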